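\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}

\title{Polygon Mutations and Hamiltonian Isotopy of Toric Fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

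\begin{abstract}
We classify the Lagrangian fibres of every closed symplectic toric
four-manifold up to Hamiltonian isotopy. Each fibre lies over the boundary of
a polygon obtained by moving the edges of the moment polygon inward at equal
speed. Two fibres over edges of such a polygon are isotopic exactly when their
arclength coordinates agree up to sign and integer combinations of the edge
lengths. We also treat the vertices and the innermost level.

The isotopies come from mutations of almost toric base diagrams with one
Delzant corner, which we follow by means of a triple of numbers. The matching
obstruction is a uniqueness theorem for small exceptional spheres in the
complement of a fibre.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines which fibres of a four-dimensional moment map are
Hamiltonian isotopic to each other. Throughout, $(X,\omega)$ is the closed
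symplectic toric manifold of a Delzant polygon $\Delta\subset\R^2$, and $T_x$
is the Lagrangian torus over an interior point $x$. We write $x\sim y$ if a
Hamiltonian diffeomorphism of $X$ takes $T_x$ to $T_y$.

Chekanov \cite{Ch} computed this relation for product tori in $\C^n$, and
Chekanov--Schlenk \cite{CS} studied product tori in Darboux charts of other
manifolds. Brendel \cite{Br} posed the problem for all toric manifolds, found
necessary conditions, and conjectured that $\sim$ is generated by symmetric
probes. Among closed four-manifolds, the answer is known when $\Delta$ is a
triangle, by Shelukhin--Tonkonog--Vianna \cite{STV}, and when it is a
rectangle, by Brendel \cite{Br} and Brendel--Kim \cite{BK}. Lou--Zhang
\cite{LZ} treat a toric degeneration of $\CP^2$. Schmitz \cite{Sc1,Sc2} used
nodal slides to find infinite families of isotopic fibres in non-monotone
toric four-manifolds. To our knowledge, the classification has remained open
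for all other Delzant polygons, even for the one-point blowup of $\CP^2$. We
settle it for all of them.

\begin{mainthm}\label{thm:A}
For every closed symplectic toric four-manifold, the relation $x\sim y$ is
given by an explicit arithmetic condition on the positions of $x$ and $y$ in
the moment polygon.
\end{mainthm}

The precise statement is Theorem~\ref{thm:class}. To construct the isotopies
we use explicit polygon mutations, as does Magill \cite{Ma}. In her work on ellipsoid embeddings into
$\CP^2\#\ov{\CP}^2$ and $S^2\times S^2$, she keeps one Delzant corner of an
almost toric base diagram and encodes the diagram by a triple, so that a
geometric mutation becomes an algebraic operation on the triple. We also keep
one corner, and record two side lengths and a count for the polygons that occur at the centre of
$\Delta$. Her mutations produce new diagrams. We look for sequences of
mutations that return to the starting diagram with the corner in a new place.

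\begin{mainthm}\label{thm:B}
Up to nodal slides, the almost toric base with one Delzant corner obtained
from $\Delta$ depends neither on which corner is kept nor on the orientation
of the boundary.
\end{mainthm}

This is made precise in Theorem~\ref{thm:flags}. The resulting isotopies do
not account for all pairs that pass the known obstructions. The following
result closes the gap.

\begin{mainthm}\label{thm:C}
An exceptional sphere of least area has a unique isotopy class in the
complement of $T_x$, provided its area is at most the affine distance from $x$
to $\partial\Delta$.
\end{mainthm}

The version we prove and use is Theorem~\ref{thm:sphere}.

Section~\ref{sec:mut} sets up the triples and proves Theorem~\ref{thm:B}.
Section~\ref{sec:iso} turns mutations into Hamiltonian isotopies.
Section~\ref{sec:obs} proves Theorem~\ref{thm:C} and shows that there are no
further isotopies, which completes the proof of Theorem~\ref{thm:A}.

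\subsection{The classification}

Write $\Delta=\{\ell_1\ge0,\dots,\ell_N\ge0\}$, where the linear part of
$\ell_j$ is the primitive inward normal $v_j$. All lengths are affine lengths.
The sphere $D_j$ over the $j$th edge has area equal to the length of that
edge. Set
\[
d(x)=\min_j\ell_j(x),\qquad M=\max d,\qquad \Delta_t=\{d\ge t\},\qquad
I(x)=\{j\mid \ell_j(x)=d(x)\}.
\]
We call $d(x)$ the \textbf{level} of $x$. By Lemma~\ref{lem:shrink},
$\Delta_t$ is a Delzant polygon for $t<M$, although some edges may shrink to a
point and disappear as $t$ grows. A point $x$ of level $h<M$ is of one of
three kinds:
\begin{itemize}
\item an \textbf{edge point}, interior to an edge of $\Delta_h$, if $|I(x)|=1$;
\item an \textbf{ordinary vertex} of $\Delta_h$, if $|I(x)|=2$;
\item a \textbf{triple point}, where an edge has just disappeared, if $|I(x)|=3$.
\end{itemize}
The set $\Delta_M$ is a point or a segment. We call it the \textbf{ridge}.

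For $h<M$, let $\Lambda_h\subset\R$ be the subgroup generated by the edge
lengths of $\Delta_h$. For $x\in\partial\Delta_h$, let $s(x)\in\R/\Lambda_h$
be the arclength along $\partial\Delta_h$ from a vertex to $x$. Up to sign,
this is independent of the vertex and the orientation.

\begin{thm}\label{thm:class}
Let $x\ne y$ be interior points of $\Delta$. Then $x\sim y$ if and only if $x$
and $y$ have the same level $h$ and one of the following holds.
\begin{itemize}
\item[(i)] $h<M$, both are edge points, and $s(x)=\pm s(y)$ in $\R/\Lambda_h$.
\item[(ii)] $h<M$ and both are ordinary vertices.
\item[(iii)] $h=M$, the polygon $\Delta_t$ is a quadrilateral for $t$ slightly
less than $M$, and $x,y$ are symmetric about the midpoint of the ridge.
\end{itemize}
\end{thm}

A subgroup of $\R$ is cyclic or dense, so we obtain the following.

\begin{cor}
The class of $x$ under $\sim$ is infinite exactly when $x$ is an edge point
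and the edge lengths of $\Delta_{d(x)}$ are not all commensurable. In that
case it is dense in $\partial\Delta_{d(x)}$.
\end{cor}

\begin{example}
Let $\Delta=\{x_1,x_2\ge0,\ b\le x_1+x_2\le1\}$ with $0<b<1/3$, so that
$X=\CP^2\#\ov{\CP}^2$. Then
\[
\Lambda_h=\begin{cases}\Z(1-3h)+\Z(b-h)&\text{if }0<h<b,\\
\Z(1-3h)&\text{if }b\le h<1/3.\end{cases}
\]
Below level $b$, the classes of edge points are dense in their level whenever
$(b-h)/(1-3h)$ is irrational. From level $b$ on, a class has at most six
points.

The invariants of \cite{Ch,Br}, namely $d(x)$, $|I(x)|$ and the group
generated by the numbers $\ell_j(x)-d(x)$, do not see this change. For
$b=1/10$, they equal $1/5$, $1$ and $\frac1{20}\Z$ at both $x=(1/5,1/4)$ and
$y=(1/5,7/20)$. But $s(x)=1/20$, $s(y)=3/20$ and $\Lambda_{1/5}=\frac25\Z$, so
$x\not\sim y$.
\end{example}

\begin{example}
A symmetric probe \cite{ABM,Br} is a segment joining interior points of two
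edges, whose primitive direction pairs to $\pm1$ with both normals. Points on
it that are symmetric about its midpoint have isotopic fibres. These moves do
not generate $\sim$ in general.

Let $\Delta=\{|x_2|\le1,\ 0\le x_1\le 7/2+3x_2\}$ and $x=(19/10,1/10)$. A
symmetric probe in $\Delta$ is horizontal or has direction $(n,1)$. The line
through $x$ with direction $(n,1)$ has its lower end on the right edge if
$n\le1$ and on the left edge if $n\ge2$. The pairing with the normal there is
$3-n$ or $n$, hence at least $2$. So the only symmetric probe through $x$ is
horizontal, and $x$ is its midpoint. However $\Lambda_{9/10}=\frac15\Z$, so
$x\sim(21/10,1/10)$.
\end{example}

\subsection{Mutations with one Delzant corner}

By a \textbf{base} we mean the base of an almost toric fibration over a disc,
regarded as an integral affine surface with nodes. We use the following
standard facts; see \cite{S} and \cite[Chapters 7 and 8]{E}.
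\begin{itemize}
\item[(A1)] A nodal trade or nodal slide changes the fibration but not the
symplectic manifold. It can be done without changing the fibres outside a
given neighbourhood of the segment swept out by the node.
\item[(A2)] An isomorphism of bases, of either orientation, is induced by a
symplectomorphism of total spaces that maps fibres to fibres outside a given
neighbourhood of the nodes.
\item[(A3)] A segment of an eigenline that joins two nodes and contains no
other node lifts to a Lagrangian sphere. Two such spheres meet once,
transversally, if their segments are consecutive on one eigenline, or cross at
one point in directions forming a lattice basis.
\end{itemize}
During trades and slides we keep the underlying set of the base fixed and
change only its affine structure. An \textbf{equivalence} of bases is a
sequence of nodal slides followed by an isomorphism. Equivalences can be
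composed and inverted. If an equivalence takes $x$ to $y$ and no slide passes
through $x$, then by (A1) and (A2) some symplectomorphism takes the fibre over
$x$ to the fibre over $y$.

A \textbf{flag} $\ff$ of $\Delta$ is a vertex together with an orientation of
$\partial\Delta$. Let $B_\ff$ be the base obtained by nodal trades at all the
other vertices. It has one corner and an oriented boundary. We write
$\ff\approx\ff'$, also for flags of different polygons, if there is an
equivalence $B_\ff\to B_{\ff'}$ that respects the boundary orientations.

\begin{thm}\label{thm:flags}
Any two flags of a Delzant polygon satisfy $\ff\approx\ff'$.
\end{thm}

Such an equivalence maps corner to corner and preserves arclength along the
boundary. These boundary maps are the source of the group $\Lambda_h$.

\begin{rmk}
We reduce Theorem~\ref{thm:flags} to the centre of $\Delta$ by parking nodes
on level sets of $d$. This technique is due to Schmitz \cite{Sc1,Sc2}, who
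obtained symplectomorphisms by sliding a parked node around its level set. For
small $h$, translations by periods of $[\omega]-hc_1$ already appear in
\cite{CS}. Keeping a corner is what lets us realize the whole group on every
level and handle the vertices.

To pass from symplectomorphisms to Hamiltonian isotopies we use, once, the
following theorem from the preprint of Li--Li--Wu \cite{LLW}: \emph{a
symplectomorphism of a closed symplectic toric four-manifold that acts
trivially on homology is symplectically isotopic to the identity.} Since
$H^1(X;\R)=0$, such a map is Hamiltonian.
\end{rmk}

\subsection{Exceptional spheres}

We identify $H^2(X)$ with $H_2(X)$ by Poincar\'e duality.

\begin{thm}\label{thm:sphere}
Suppose that $D_e^2=-1$, put $\eps=\omega(D_e)$, and assume that
$[\omega]-\eps c_1$ is nonnegative on every $D_j$. If $\eps\le d(x)$, then
every embedded symplectic sphere in $X\setminus T_x$ with class
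$[D_e]\in H_2(X)$ is carried to $D_e$ by a compactly supported Hamiltonian
isotopy of $X\setminus T_x$.
\end{thm}

The theorem allows a Hamiltonian diffeomorphism between two fibres to be blown
down together with $X$. This is why edges that have disappeared by level $h$
do not contribute to $\Lambda_h$.

\section{Mutations from triples}\label{sec:mut}

In Section~\ref{ss:shrink} we describe the polygons $\Delta_t$ and encode the
innermost one by a triple. In Section~\ref{ss:triples} we prove
Theorem~\ref{thm:flags} for that polygon by mutating the triple. In
Section~\ref{ss:park} we extend the result outward.

\subsection{Shrinking the polygon}\label{ss:shrink}

The evolution of $\Delta_t$ is well known; see for instance \cite{MS,Sc2}. We
include what we need. We will use twice the following consequence of
Riemann--Roch on the projective toric surface $X$:
\begin{equation}\label{eq:RR}
\text{if $\omega(A)>0$ and $A^2+c_1(A)\ge0$, then $A\in H_2(X;\Z)$ is effective.}
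\end{equation}
Indeed $h^2(A)=h^0(K-A)=0$ because $\omega(K-A)<0$, and $\chi(A)\ge1$.

\begin{lemma}\label{lem:shrink}
Let $0\le t<M$.
\begin{itemize}
\item[(i)] The polygon $\Delta_t$ is Delzant. If an edge $e$ disappears at a
level $\delta_e<M$, then its neighbours $i,j$ at that moment survive past
$\delta_e$, and $\ell_e=\ell_i+\ell_j-\delta_e$. Thus the toric surface $X_t$
of $\Delta_t$ is obtained from $X$ by successively blowing down the edges with
$\delta_e\le t$.
\item[(ii)] Let $E_e\in H_2(X)$ be the total transform of the curve over such
an edge $e$. Then $\omega(E_e)=\delta_e$, and the $E_e$ are the only
exceptional classes of area less than $M$.
\end{itemize}
\end{lemma}

\begin{proof}
Until an edge disappears, the $j$th edge of $\Delta_t$ has length
$\omega(D_j)-t(2+D_j^2)$, which is the value of $[\omega]-tc_1$ on $D_j$. Let
$\delta$ be the first level at which some of these lengths vanish, and suppose
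$\delta<M$. The square of $[\omega]-\delta c_1$ is twice the area of
$\Delta_\delta$, so it is positive. By the Hodge index theorem, the vanishing
edges span a negative definite lattice. Their lengths are decreasing, so they
have square at least $-1$. Hence they are pairwise disjoint $(-1)$-curves.
This gives $v_e=v_i+v_j$ and $\ell_e=\ell_i+\ell_j-\delta$. In particular
$\ell_e>t$ on $\Delta_t$ for $t>\delta$. Repeating the argument with
$\Delta_\delta$ proves (i).

The K\"ahler class of $X_t$ pulls back to the nef class
\[
\omega_t=[\omega]-tc_1-\sum_{\delta_e\le t}(t-\delta_e)E_e .
\]
The $E_e$ are pairwise orthogonal exceptional classes, and $\omega_t(E_e)=0$
at $t=\delta_e$ gives $\omega(E_e)=\delta_e$. Let $E$ be any other exceptional
class. Then $E\cdot E_e\ge0$ by positivity of intersections \cite{Mc}, and
$\omega_t(E)\ge0$ by \eqref{eq:RR}. So $\omega(E)\ge t$ for all $t<M$.
\end{proof}

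Fix a level $t_1<M$ above all the $\delta_e$ and put $Q=\Delta_{t_1}$. We
rescale $\omega$ so that $M-t_1=1$.

\begin{definition}
A \textbf{strip polygon} is a polygon
\[
\{\,|x_2|\le1,\ \ -1+\lambda(x_2)\le x_1\le m+1-\rho(x_2)\,\},\qquad m\ge0,
\]
whose top and bottom edges have positive lengths $p$ and $q$, and where each
of $\lambda,\rho$ has the form $kx_2$ or $\max(kx_2,(k+1)x_2)$ for some
$k\in\Z$. In the first case we call that end \textbf{single}, and in the
second \textbf{double}. If $n\in\{0,1,2\}$ is the number of double ends, the
\textbf{triple} of the polygon is $\Tt=(p,q,n)$.
\end{definition}

Strip polygons are Delzant. One reads off that
\begin{equation}\label{eq:triple}
p+q=2m+4-n,\qquad p,q\in m+\Z,\qquad p-q\in2\Z\ \text{ if }n=0.
\end{equation}
Every triple with $p,q>0$ satisfying \eqref{eq:triple} occurs, and it
determines the polygon $Q(\Tt)$ up to an integral affine map. When $n=1$ we
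put the double end on the right. The case $n=0$ gives the quadrilaterals for
$\CP^2\#\ov{\CP}^2$ and $S^2\times S^2$.

\begin{lemma}\label{lem:inner}
The polygon $Q$ is the triangle of $\CP^2$ or a strip polygon. In the second
case the ridge is $[0,m]\times\{0\}$, and the K\"ahler class of $X_Q=X_{t_1}$
is $c_1+mF$, where $F$ is the sum of the edges of either end.
\end{lemma}

\begin{proof}
If the ridge is a point, all edges vanish at level $M$, so $X_Q$ is monotone.
The five monotone Delzant polygons are the triangle and the strip polygons
with $m=0$.

If the ridge is a segment, $Q$ has two edges parallel to it, and all other
edges vanish at level $M$. These other edges have square at least $-1$ and
form two fibres of a toric ruling. A fibre with no component of square less
than $-1$ is a $0$-curve or a pair of $(-1)$-curves. Each end edge is at
distance $1$ from the corresponding end of the ridge. This gives the stated
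form. Finally, the K\"ahler class minus $c_1$ has value $m$ on the top and
bottom edges and $0$ on the others, so it equals $mF$.
\end{proof}

\subsection{Mutations of triples}\label{ss:triples}

Call the left vertices of $Q(\Tt)$, from top to bottom, $Y,W,O$, and the right
vertices $Y',W',O'$. The vertices $W$ and $W'$ exist only at double ends.
Write $[V,\Tt]$ for the counterclockwise flag at the vertex $V$, and use a bar
for the opposite orientation. Put $\kappa=2$ if $n=0$ and $\kappa=1$
otherwise, and define
\[
\nu(p,q,n)=(p-\kappa,\,q+\kappa,\,n)\quad\text{for }p>\kappa,\qquad\qquad
\iota(p,q,n)=(q,p,n).
\]

Suppose that mutation at a vertex turns one Delzant polygon into another. This
mutation amounts to sliding the node of that vertex across the polygon. So it
gives an equivalence between the flags at any other vertex and at its image.

\begin{lemma}\label{lem:moves}
\begin{itemize}
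\item[(i)] If $p>\kappa$, mutation at $O'$ takes $Q(\Tt)$ to $Q(\nu\Tt)$. We
have $[V,\Tt]\approx[V,\nu\Tt]$ for each left vertex $V$, and
\begin{align*}
&[Y',\Tt]\approx[O',\nu\Tt] &&\text{if }n=0,\\
&[Y',\Tt]\approx[W',\nu\Tt],\quad [W',\Tt]\approx[O',\nu\Tt]&&\text{if }n\ge1.
\end{align*}
\item[(ii)] $[Y,\Tt]\approx\ov{[O,\iota\Tt]}$.
\item[(iii)] $[V',\Tt]\approx\ov{[V,\Tt]}$ for each left vertex $V$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), shear horizontally so that $O'=(m,-1)$. Then $Y'=(m+2,1)$ if $n=0$,
while $W'=(m+1,0)$ and $Y'=(m+1,1)$ if $n\ge1$. The eigenline of $O'$ is
$x_1=m$. It meets the interior of the top edge exactly when $p>\kappa$. The
mutation applies $(x_1,x_2)\mapsto(x_1,x_2-x_1+m)$ to the part on the right of
this line, and the claims can be read off.

Part (ii) is reflection in the horizontal axis. For $n=0$ or $2$, part (iii)
is reflection in a vertical line. For $n=1$, first mutate at $W'$, whose
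eigenline is $x_2=0$. This makes the right end single and the left end double
without changing $p$ or $q$. Then reflect in a vertical line.
\end{proof}

\begin{prop}\label{prop:innerflags}
Any two flags of $Q$ are equivalent.
\end{prop}

\begin{proof}
For the triangle, the square $Q(2,2,0)$ and the hexagon $Q(1,1,2)$, the
integral affine symmetries act transitively on flags. Exclude these, and let
$\mathcal F$ be the set of triples reached from the triple of $Q$ by powers of
$\nu^{\pm1}$. By \eqref{eq:triple}, $\mathcal F$ is preserved by $\iota$ and
has at least two elements.

By Lemma~\ref{lem:moves}(i), the class $\mathbf y$ of $[Y,\Tt]$ is the same
for all $\Tt\in\mathcal F$. By (ii) and (iii), the counterclockwise flags at
$O$, $Y'$, $O'$ have classes $\ov{\mathbf y}$, $\ov{\mathbf y}$, $\mathbf y$.
Each $\Tt\in\mathcal F$ is the source or the target of a move $\nu$. So by (i)
and (iii), the flags at $W'$ and $W$ also have class $\mathbf y$ or
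$\ov{\mathbf y}$.

It remains to show that $\mathbf y=\ov{\mathbf y}$. If $n=0$, one move $\nu$
identifies a counterclockwise flag at $Y'$ with one at $O'$, which is the
claim. If $n\ge1$ and $m>0$, then $\mathcal F$ contains the three triples with
$p=m+2,\ m+1,\ m$, and two consecutive moves do the same. The only case left
is the monotone pentagon $\{|x_1|,|x_2|\le1,\ x_1+x_2\le1\}$. There the
symmetry $x_1\leftrightarrow x_2$ fixes a vertex and reverses the orientation.
\end{proof}

\subsection{Parking nodes}\label{ss:park}

As $t$ grows, each vertex of $\Delta_t$ moves along the eigenline of that
corner. The paths of two vertices merge at each triple point.

\begin{lemma}\label{lem:park}
Let $0<t<M$. Choose at most one vertex of $\Delta$, and let $R$ be its path.
By nodal trades at all other vertices, followed by nodal slides, one obtains a
base $B$ with the following properties.
\begin{itemize}
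\item[(i)] The nodes in $\{d\le t\}$ correspond to the edges with
$\delta_e\le t$. The node for $e$ lies on level $\delta_e$, off $R$, and its
eigenline is tangent to that level.
\item[(ii)] Near $\{d\le t\}$, away from the nodes and from $R$, the function
$d$ is integral affine with primitive differential. The path $R$ is straight,
and near it $d$ is modelled on $\min(x_1,x_2)$ plus a constant.
\item[(iii)] The set $\{d>t\}$ is the interior of a base $B_t$ obtained from
$\Delta_t$ by nodal trades at all vertices not on $R$.
\end{itemize}
The slides can be chosen to avoid any given finite set of edge points and all
points of $R$ other than triple points.
\end{lemma}

We say that $B$ is \textbf{parked up to level $t$}, and we call the nodes in
(i) \textbf{parked}.

\begin{proof}
Slide the nodes along the paths of their vertices, level by level. Behind a
node, the monodromy takes the function $\ell_i$ on one side of the path to the
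function $\ell_j$ on the other. So $d$ becomes affine there.

Near a triple point $P$ of level $\delta$, choose coordinates with
$\ell_i=x_1$, $\ell_j=x_2$ and $\ell_e=x_1+x_2-\delta$. The two paths reach
$P=(\delta,\delta)$ in the directions $(1,0)$ and $(0,1)$. If one of them is
$R$, let it be the second. Slide the node on the first path slightly past $P$
and leave it there. It now lies on level $\delta$, with horizontal eigenline.
Crossing its cut upward takes $\ell_e$ to $\ell_i$ and fixes $\ell_j$, so it
takes the direction $(0,1)$ to $(1,1)$. Hence the second path continues
straight into the outgoing path. In the chart from below,
$d=\min(\ell_e,\ell_j)$ on both sides of level $\delta$ near this path.

If the second path carries a node, slide that node through $P$ and continue.
Stop the unparked nodes slightly above level $t$.
\end{proof}

\begin{lemma}\label{lem:extend}
Let $B,B'$ be bases for $\Delta$ parked up to level $t$, both with a corner or
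both without. Let $\Phi\colon B_t\to B'_t$ be an equivalence. Let $x$ be the
corner of $B_t$ if there is one. Otherwise let $x\in\partial B_t$ be any point
such that neither $x$ nor $\Phi(x)$ is a parked node. Then $\Phi$ extends to
an equivalence $B\to B'$. The additional slides move only parked nodes and
avoid $x$ and $\Phi(x)$.
\end{lemma}

\begin{proof}
Choose $\eta>0$ so that the band $\{t<d\le t+\eta\}$ meets no node and no
slide of $\Phi$. On this band $\Phi$ is an isomorphism. It preserves $d$,
because $d-t$ is the affine distance to $\partial B_t$.

If there are corners, let $R,R'$ be their paths. Otherwise, let $R$ be a
straight segment through $x$ whose primitive direction has $d$-derivative $1$.
Let $R'$ be the straight segment through $\Phi(x)$ that extends the image of
the upper part of $R$. Continue both segments down to level $0$, first sliding
aside any parked node in the way. Orient the level circles of $B$ and $B'$
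compatibly with $\Phi$.

On the collar $\{d\le t+\eta\}\subset B$, let $\varsigma$ be arclength along
the level circles, measured from $R$. Let $L(u)$ be the perimeter of
$\Delta_u$. The map $(\varsigma,d)$ identifies the collar, cut open along $R$,
with
\[
\{0\le d\le t+\eta,\ \ 0\le \varsigma\le L(d)\}.
\]
The direction of $R$ and the direction of the levels form a lattice basis. So
$(\varsigma,d)$ is an integral affine chart away from horizontal cuts running
from the parked nodes to the side $\varsigma=L(d)$. Across each cut the
transition is the unit shear of a node with horizontal eigenline. The two
sides are glued by the standard model along $R$ in Lemma~\ref{lem:park}(ii).
Therefore the collar is determined by the $\varsigma$-coordinates of its
parked nodes.

The same holds for $B'$, which has the same number of parked nodes on each
level. Slide these nodes within the intervals $0<\varsigma<L(d)$ until their
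coordinates agree. The identity in the coordinates $(\varsigma,d)$ is then an
isomorphism of collars. It agrees with $\Phi$ on the band, so the two maps
glue.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flags}]
Park $B_\ff$ and $B_{\ff'}$ up to level $t_1$. The two flags determine flags
of $Q$, which are equivalent by Proposition~\ref{prop:innerflags}. Extend this
equivalence by Lemma~\ref{lem:extend}.
\end{proof}

\section{From mutations to isotopies}\label{sec:iso}

We now prove the ``if'' part of Theorem~\ref{thm:class}. We first construct a
symplectomorphism taking $T_x$ to $T_y$, and then correct its action on
homology.

\subsection{Constructing symplectomorphisms}

\begin{prop}\label{prop:symp}
If $x$ and $y$ satisfy (i), (ii) or (iii) of Theorem~\ref{thm:class}, then a
symplectomorphism of $X$ takes $T_x$ to $T_y$.
\end{prop}

\begin{proof}
In case (ii), choose vertices of $\Delta$ whose paths pass through $x$ and
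$y$. Let $B$ and $B'$ be the corresponding bases parked up to level $h$. Their
fibres over $x$ and $y$ are $T_x$ and $T_y$. Theorem~\ref{thm:flags}, applied
to $\Delta_h$, gives an equivalence $B_h\to B'_h$. By Lemma~\ref{lem:extend}
it extends to an equivalence that takes $x$ to $y$ with no slide through $x$.

In case (i), let $B$ be a base without corner, parked up to level $h$ by
slides that avoid $x$ and $y$. For any two flags of $\Delta_h$,
Theorem~\ref{thm:flags} gives an equivalence, which is an isomorphism near the
corners. After a small nodal trade at these corners it becomes an equivalence
$B_h\to B_h$. It acts on $\partial\Delta_h$ by the isometry that takes one
flag to the other.

These isometries include the reflection in a vertex and the translation by
each edge length. So they generate all maps $s\mapsto\pm s+\lambda$ with
$\lambda\in\Lambda_h$. Hence some equivalence $B_h\to B_h$ takes $x$ to $y$,
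and we apply Lemma~\ref{lem:extend}.

In case (iii), park a base without corner up to level $t_1$, placing the four
nodes of $Q$ symmetrically near its vertices. The integral affine reflection
of $Q$ that exchanges its two ends reverses the ridge, so it takes $x$ to $y$.
Extend it by Lemma~\ref{lem:extend}. No slide meets the ridge.
\end{proof}

\subsection{Correcting the action on homology}

Let $G_Q$ be the group of isometries of $H_2(X_Q;\Z)$ that fix $c_1$ and the
K\"ahler class. A \textbf{root} is a class of square $-2$ orthogonal to $c_1$.

\begin{lemma}\label{lem:topspheres}
The group $G_Q$ is a finite Weyl group. It is trivial if $Q$ is a
quadrilateral with $m>0$. For any base of $Q$ with at most one corner, there
are Lagrangian spheres over the interior of the base whose classes are, up to
sign, simple roots of $G_Q$.
\end{lemma}

\begin{proof}
The isometries fixing $c_1$ form the Weyl group of the roots
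\cite[\S8.2]{Do}. This group is trivial for $\CP^2$ and its one-point blowup.
It has type $A_1$ for $S^2\times S^2$ and the two-point blowup, and type
$A_2\times A_1$ for the three-point blowup. The stabilizer of $c_1+mF$ is
generated by the reflections in the roots orthogonal to $mF$. In the two cases
of type $A_1$, the root pairs to $\pm1$ with $F$. So $G_Q$ is nontrivial only
for the square, the monotone pentagon and the hexagons.

By Proposition~\ref{prop:innerflags}, it suffices to treat one choice of
corner. The square and the monotone pentagon each have two vertices with a
common eigenline. Keep the corner at a third vertex and apply (A3).

Now let $Q$ be a hexagon. Keep the corner at $O$, and use the coordinates of
Lemma~\ref{lem:moves}(i). Let $S$ be the class of the bottom edge and $E$ the
class of the edge $O'W'$. Let $E'$ be the class of either edge of the left
end. The roots orthogonal to $F$ are $\pm(E-E')$ and $\pm(F-E-E')$, and each
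of them pairs nontrivially with $E$.

Trade the vertices $W$ and $W'$. Their nodes lie on the line $x_2=0$ and give
a Lagrangian sphere $\Sigma_0$. It is disjoint from the boundary spheres over
the left end and the bottom edge. So it is orthogonal to $F$ and $S$.

Alternatively, trade $W$, $O'$ and $Y'$, and slide the node of $O'$ slightly
past $(m,0)$. The eigenline of $Y'$ crosses the cut of this node at $(m,0)$
and continues horizontally to the node of $W$. This gives a sphere $\Sigma_1$.
The boundary spheres between the untraded vertices $Y$, $O$, $W'$ show that
$\Sigma_1$ is orthogonal to $F$ and $S+E$.

If $\Sigma_1$ were homologous to $\pm\Sigma_0$, it would be orthogonal to $E$,
which is impossible. So $\Sigma_0$ and $\Sigma_1$ represent the two pairs of
roots orthogonal to $F$. Both spheres survive small trades at the remaining
vertices other than $O$. This finishes the case $m>0$.

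If $m=0$, the vertices $O'$ and $Y$ lie on the eigenline $x_1=0$. They give a
third sphere $\Sigma_2$, with $\Sigma_0\cdot\Sigma_2=\pm1$. So
$\Sigma_0,\Sigma_2$ are simple roots of the factor $A_2$. No root of $A_2$ is
orthogonal to $\Sigma_0$, so $\Sigma_1$ is the root of the factor $A_1$.
\end{proof}

\begin{prop}\label{prop:correct}
Let $y$ be an edge point, an ordinary vertex, or a point as in
Theorem~\ref{thm:class}(iii). For every symplectomorphism $\phi$ of $X$ there
is a symplectomorphism $\psi$ that is the identity near $T_y$ and acts on
$H_2(X)$ as $\phi$ does.
\end{prop}

\begin{proof}
If $d(y)<M$, we may assume that $t_1>d(y)$. For $\delta<M$, let $n_\delta$ be
the number of edges that disappear at level $\delta$. Let $G_X$ be the image
of $\operatorname{Symp}(X)$ in $\operatorname{Aut}H_2(X;\Z)$. By
Lemma~\ref{lem:shrink}(ii), an element of $G_X$ permutes the classes $E_e$ of
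each area. If it fixes them all, it is determined by its restriction to their
orthogonal complement $H_2(X_Q;\Z)$, and this restriction lies in $G_Q$. Hence
\begin{equation}\label{eq:order}
|G_X|\le|G_Q|\cdot\prod_\delta n_\delta!\,.
\end{equation}

Park a base up to level $t_1$ by slides that avoid $y$. If $y$ is an ordinary
vertex, keep a corner whose path $R$ passes through $y$. Otherwise keep no
corner. From each level circle that carries parked nodes, remove one point:
its point on $R$ if there is a corner, the point $y$ if the circle contains
it, and otherwise any point that is not a node. What remains is an eigenline
through $n_\delta$ nodes. By (A3) it gives a chain of Lagrangian spheres of
type $A_{n_\delta-1}$. Add the spheres of Lemma~\ref{lem:topspheres}, which
lie over $\{d>t_1\}$. There are none of the latter in case (iii).

All these spheres are disjoint from $T_y$, and spheres from different groups
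are disjoint from each other. The Dehn twist in a sphere is supported near it
and acts on homology as the reflection in its class. The intersection matrix
of the spheres shows that these reflections generate a Weyl group whose order
is the right side of \eqref{eq:order}. So they generate $G_X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}, sufficiency]
Take $\phi$ from Proposition~\ref{prop:symp} and $\psi$ from
Proposition~\ref{prop:correct}. Then $\psi^{-1}\phi$ takes $T_x$ to $T_y$ and
acts trivially on homology. By \cite{LLW} it is Hamiltonian.
\end{proof}

\section{Obstructions to isotopy}\label{sec:obs}

We first deduce the ``only if'' part of Theorem~\ref{thm:class} from
Theorem~\ref{thm:sphere}. The proof of the latter follows in
Section~\ref{ss:sphere}.

\subsection{Blowing down an isotopy}

The group $H_2(X,T_x;\Z)$ has a basis of disc classes $\beta_1,\dots,\beta_N$,
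with
\[
\beta_j\cdot D_k=\delta_{jk},\qquad \partial\beta_j=v_j,\qquad
\omega(\beta_j)=\ell_j(x),\qquad \mu(\beta_j)=2,
\]
where $\mu$ is the Maslov index. The kernel of $\partial$ is $H_2(X;\Z)$. We
use the same symbols for all fibres. The next lemma is Brendel's obstruction
\cite{Br}, which rests on \cite{Ch}. We recall the short proof.

\begin{lemma}\label{lem:Brendel}
If a Hamiltonian diffeomorphism $\phi$ takes $T_x$ to $T_y$, then $d(x)=d(y)$,
and $\phi_*$ maps $\{\beta_j\mid j\in I(x)\}$ onto $\{\beta_j\mid j\in I(y)\}$.
\end{lemma}

\begin{proof}
Present $X$ as a symplectic quotient of $\C^N$. Then $T_x$ lifts to the
product torus with areas $\ell_j(x)$, whose first homology is $H_2(X,T_x)$.
The map $\phi$ lifts to a Hamiltonian diffeomorphism between the two product
tori. The displacement energy of a product torus is its smallest area
\cite{Ch,CS}. Apply this to the nearby product tori, indexed by small classes
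$\xi\in H^2(X,T_x;\R)$. It shows that $\phi$ identifies the germ
$\xi\mapsto d(x)+\min_{j\in I(x)}\xi(\beta_j)$ with the corresponding germ for
$y$. This germ determines $d(x)$ and the set of classes in the minimum.
\end{proof}

Given $h$, let $\Delta'$ be the polygon obtained from $\Delta$ by deleting the
inequality $\ell_e\ge0$ for each edge with $\delta_e\le h$ and $\delta_e<M$.
Let $X'$ be its toric manifold. The edges of $\Delta'$ correspond to those of
$\Delta_h$ if $h<M$, and to those of $Q$ if $h=M$. We regard $H_2(X',T_x)$ as
the span of the $\beta_j$ with $j$ an edge of $\Delta'$.

\begin{lemma}\label{lem:blowdown}
Let $\phi$ be a symplectomorphism of $X$ that acts trivially on $H_2(X)$ and
takes $T_x$ to $T_y$, where $d(x)=d(y)=h$. Then there is a symplectomorphism
$\phi'$ of $X'$ that acts trivially on $H_2(X')$, takes $T_x$ to $T_y$, and
acts on $H_2(X',T_x)$ as the restriction of $\phi_*$.
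\end{lemma}

\begin{proof}
We delete one edge at a time. Let $e$ be an edge to be deleted with $\delta_e$
minimal. Then $D_e$ is a $(-1)$-sphere of area $\delta_e\le h$, and
$[\omega]-\delta_ec_1$ is nonnegative on all edges. By
Theorem~\ref{thm:sphere}, we may compose $\phi$ with a Hamiltonian isotopy
supported away from $T_y$ so that $\phi(D_e)=D_e$.

The symplectomorphism group of $S^2$ and the gauge group of the symplectic
normal bundle of $D_e$ are connected. So after a further isotopy supported
near $D_e$, the map $\phi$ is the identity near $D_e$. Now $X\setminus D_e$ is
the complement of a closed toric ball in the blowdown, and $\phi$ extends over
this ball by the identity. The relative homology of the blowdown is
$H_2(X\setminus D_e,T_x)$, which is the span of the $\beta_j$ with $j\ne e$.

Deleting $e$ does not change $\Delta_t$ for $t\ge\delta_e$. So the levels of
$x$ and $y$ and the remaining $\delta$'s are unchanged, and we can repeat.
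\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}, necessity]
Let $\phi$ be Hamiltonian with $\phi(T_x)=T_y$ and $x\ne y$. By
Lemma~\ref{lem:Brendel}, $x$ and $y$ have the same level $h$, and
$|I(x)|=|I(y)|$. Let $\phi'$ be as in Lemma~\ref{lem:blowdown}.

\smallskip\noindent\textbf{Case 1: vertices with $h<M$.}
If $|I(x)|=2$, then (ii) holds. Suppose $I(x)=\{i,e,j\}$ with $v_e=v_i+v_j$.
Then $\beta_i+\beta_j-\beta_e$ is, up to sign, the only primitive class of
$H_2(X)$ in the span of these three discs. It is fixed by $\phi_*$, so
Lemma~\ref{lem:Brendel} gives $I(y)=I(x)$. This forces $x=y$, a contradiction.

\smallskip\noindent\textbf{Case 2: edge points and interior points of the ridge.}
Choose $i\in I(x)$, and let $\phi_*\beta_i=\beta_{i'}$ with $i'\in I(y)$. Let
$k$ and $k'$ be edges of $\Delta'$ adjacent to $i$ and $i'$. Both $(v_i,v_k)$
and $(v_{i'},v_{k'})$ are lattice bases. By Lemma~\ref{lem:blowdown},
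\[
\phi_*\beta_k=\pm\beta_{k'}+a\beta_{i'}+A,\qquad a\in\Z,\quad A\in H_2(X';\Z).
\]
The functional $\omega-h\mu/2$ is preserved by $\phi$ and vanishes on
$\beta_{i'}$. Applying it gives
\begin{equation}\label{eq:key}
\ell_k(x)-h=\pm\big(\ell_{k'}(y)-h\big)+([\omega]-hc_1)(A).
\end{equation}

Suppose $h<M$. Then $\ell_k(x)-h$ is the distance from $x$ to a vertex of
$\Delta_h$, and likewise for $y$. On $H_2(X')$, the class $[\omega]-hc_1$ is
the K\"ahler class of $X_h$. The edges generate $H_2(X';\Z)$, so the last term
lies in $\Lambda_h$. This proves (i).

Suppose $h=M$. Let $\sigma(x)\in[0,m]$ be the distance from $x$ to the left
end of the ridge. Take $k$ and $k'$ in the left end of $Q$. Since
$[\omega]-Mc_1=mF$ on $H_2(X')$, equation \eqref{eq:key} says that
$\sigma(x)\equiv\pm\sigma(y)$ modulo $m$. As $x\ne y$, we get
$\sigma(y)=m-\sigma(x)$.

\smallskip\noindent\textbf{Case 3: the remaining conditions on the ridge.}
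The endpoints of the ridge are its only points with $|I|\ge3$. Together with
Case 2, this shows that for $h=M$ the points $x$ and $y$ are always symmetric
about the midpoint. It remains to show that $Q$ has no double end.

Suppose that the right end is double. Its two edges are $(-1)$-spheres of area
$M$ in $X'$, and $[\omega]-Mc_1=mF$ is nonnegative on all edges. By
Theorem~\ref{thm:sphere}, $\phi'$ preserves their classes in the groups
$H_2(X'\setminus T)\cong H^2(X',T)$, where $T=T_x$ or $T_y$. In these groups
the $D_j$ form a basis. Let $F_L$ and $F_R$ be the sums of the $D_j$ over the
left and right ends. Then $\phi'_*F_R=F_R$. For $T_x$ we have
\[
[\omega]-\tfrac M2\mu=\sum_j(\ell_j(x)-M)D_j=mF_R+\sigma(x)(F_L-F_R),
\]
and similarly for $T_y$. Therefore
$\sigma(x)\,\phi'_*(F_L-F_R)=\sigma(y)(F_L-F_R)$. The class $F_L-F_R$ is
primitive, so $\sigma(x)=\sigma(y)$. This is a contradiction, and (iii) holds.
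\end{proof}

\subsection{Exceptional spheres in the complement of a fibre}\label{ss:sphere}

Let $T=T_x$ and $\eps$ be as in Theorem~\ref{thm:sphere}, and let $C$ be the
given sphere. Choose a flat metric on $T$ and a Weinstein neighbourhood $U$ of
$T$ disjoint from $C$ and the $D_j$. Then $X\setminus T$ has a negative
cylindrical end modelled on the unit cotangent bundle of $T$. The closed Reeb
orbits are the closed geodesics. They form one circle family for each nonzero
class in $H_1(T)$, and their length depends only on that class.

We use compatible almost complex structures that equal a fixed cylindrical one
on $U\setminus T$. A \textbf{curve} is a nonconstant finite energy holomorphic
map to $X\setminus T$ from a sphere with $k\ge0$ punctures. It has a class in
$H_2(X,T)$, a positive area $\omega(u)$ and an even Maslov index $\mu(u)$. We
need three standard facts.

\begin{itemize}
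\item[(C1)] \emph{Compactness} \cite{BEHWZ}. For a compact family of almost
complex structures, curves of bounded area have finitely many classes and
boundedly many punctures. A sequence of them has a subsequence converging to a
building of genus zero, with top level in $X\setminus T$ and lower levels in
the symplectization. The classes of the top-level components add up to the
class of the curves.
\item[(C2)] \emph{Genericity.} For a generic path $J_\tau$, the pairs
$(\tau,u)$ with $u$ simple form a manifold of dimension $k+\mu(u)-1$; see
\cite[\S3]{DGI} for the index formula. The pairs with $u$ not immersed lie in
the image of a manifold of dimension two less \cite{OZ}. These statements only
require perturbing $J$ near one injective point of $u$. By Stokes' theorem,
every simple curve has such points outside $\ov U$.
\item[(C3)] \emph{Automatic transversality} \cite{W}. Let $u$ be immersed. A
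nonzero infinitesimal normal deformation of $u$ that fixes all asymptotic
orbits has at most $\mu(u)/2-2$ zeros. Indeed, with the orbits fixed, all ends
have odd Conley--Zehnder index and the Fredholm index is $\mu(u)-2$. So the
normal Chern number is $\mu(u)/2-2$.
\end{itemize}

Choose $J_0$ making all the $D_j$ holomorphic, and $J_1$ making $C$
holomorphic. An embedded $(-1)$-sphere persists under small changes of $J$. So
after a small isotopy of $C$, we may assume that $J_1$ is generic. Join $J_0$
to $J_1$ by a path $J_\tau$ that is generic for $\tau\in(0,1]$.

\begin{lemma}\label{lem:small}
For $\tau=0$, every punctured curve has area at least $\eps$. For $\tau>0$,
every closed curve has area at least $\eps$.
\end{lemma}

\begin{proof}
A punctured $J_0$-curve is not contained in any $D_j$, so $u\cdot D_j\ge0$ for
all $j$. Its area $\sum_j\ell_j(x)\,u\cdot D_j$ is positive, hence at least
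$d(x)\ge\eps$.

For $\tau>0$ it suffices to consider a simple closed curve, in a class $A$. By
(C2) we have $c_1(A)\ge1$, and adjunction gives $A^2\ge c_1(A)-2$. So $A$ is
effective on the toric surface by \eqref{eq:RR}. The class $[\omega]-\eps c_1$
is nef, so $\omega(A)\ge\eps c_1(A)\ge\eps$.
\end{proof}

The key point is that small curves of positive Maslov index cannot be created
along the path.

\begin{prop}\label{prop:nosmall}
For no $\tau\in[0,1]$ is there a punctured $J_\tau$-curve with $\mu(u)\ge2$
and $\omega(u)<\eps$.
\end{prop}

\begin{proof}
Suppose there is one. By (C1), we can choose such a curve with the least
possible area $a$, and then with the least number $k$ of punctures. Let
$\mu=2r+2$ be its Maslov index. Let $\Mm$ be the space of pairs $(\tau,u)$
with the same class and with $k$ labelled punctures. All these curves are
simple. Otherwise the underlying simple curve would have positive Maslov index
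and smaller area.

\smallskip\noindent\textbf{Claim 1: $\Mm$ is compact and $\tau>0$ on $\Mm$.}
Consider a limit building. Its top level has total area $a<\eps$ and contains
a punctured component. By Lemma~\ref{lem:small}, the limiting $\tau$ is
positive and there is no nonconstant closed component. The Maslov indices add
up to $\mu\ge2$, so some component has Maslov index at least $2$. By the
choice of $a$, it is the only nonconstant top-level component. By the choice
of $k$, it has at least $k$ punctures.

The building has genus zero, so a separate tree of lower components hangs from
each of these punctures. Each tree has a negative end, because closed
geodesics are homologically nontrivial in $T$. There are only $k$ negative
ends in all, so each tree has exactly one. This end has the same homology
class, and hence the same length, as the orbit at the top of the tree.
Therefore the tree consists of trivial cylinders. By stability the building
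has no lower levels and no constant components, so it lies in $\Mm$.

\smallskip
Let $\Mm_r$ be the space of elements of one component of $\Mm$ together with
$r$ distinct marked points. By (C2) it has dimension $1+k+4r$. Recording the
asymptotic orbits and the images of the marked points gives a map
\[
\operatorname{ev}\colon\Mm_r\to(S^1)^k\times(X\setminus T)^r,
\]
whose target has dimension $k+4r$.

\smallskip\noindent\textbf{Claim 2: $(\tau,\operatorname{ev})$ is a local
diffeomorphism at immersed curves.}
A vector in the kernel of its differential gives a normal deformation with $J$
fixed. This deformation fixes the asymptotic orbits and vanishes at the $r$
marked points. By (C3) a nonzero one has at most $r-1$ zeros. So the
deformation is zero, and then the marked points do not move either. The
differential is thus injective, and the dimensions agree.

\smallskip
By (C2), immersed curves are dense in $\Mm_r$. So the image of
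$\operatorname{ev}$ contains an open set. The non-immersed locus has dimension
at most $k+4r-1$, so its image has measure zero. Hence there is a value $z$ of
$\operatorname{ev}$, with $r$ distinct points in $X\setminus T$, whose
preimage is nonempty and consists of immersed curves.

This preimage is compact by Claim 1, because marked points with fixed distinct
images can neither collide nor run into a puncture. So $\tau$ attains a
positive minimum on it. This contradicts Claim 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
For each $\tau$ there is at most one embedded $J_\tau$-sphere in
$X\setminus T$ with class $[D_e]\in H_2(X)$, by positivity of intersections.
By automatic transversality, the set of $\tau$ for which it exists is open,
and the sphere depends smoothly on $\tau$. This set contains $0$. We show that
it is closed in $(0,1]$.

Consider a limit building of these spheres at some $\tau>0$. Its top level has
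total area $\eps$ and total Maslov index $2$. Suppose it has at least two
nonconstant components. Then each has area less than $\eps$. None is closed,
by Lemma~\ref{lem:small}, and one has Maslov index at least $2$. This
contradicts Proposition~\ref{prop:nosmall}.

So there is a single nonconstant top-level component. It has no punctures,
since a tree hanging from a puncture would need a negative end. It has
$c_1=1$, so it is simple, and it is embedded by adjunction. This proves
closedness.

We obtain a smooth family of embedded symplectic spheres in $X\setminus T$
that joins $D_e$ to $C$. Since $H^1(S^2)=0$, it is induced by a Hamiltonian
isotopy supported near the union of the spheres.
\end{proof}

\end{document}
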